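\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\def\PP{\mathbb P}\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\CC{\mathbb C}
\def\kk{\Bbbk}\def\CN{\mathcal N}\def\CE{\mathcal E}
\def\fm{\mathfrak m}\def\fc{\mathfrak c}
\def\bA{\mathbf A}\def\bD{\mathbf D}\def\bE{\mathbf E}
\def\dd{\mathrm d}\def\dc{\mathrm d^c}
\def\<#1>{\langle#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\let\ge\geqslant\let\le\leqslant

\begin{document}

\title{On the number of generators of the group of a plane curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

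\subjclass{Primary: 14H30; Secondary: 14H50, 58E20}

\begin{abstract}
We show that every finite solvable quotient of the fundamental group of an irreducible plane curve of degree $d$ and class $d^*$, with arbitrary singularities, is generated by $\lceil d^2/(d+d^*)\rceil$ meridians. We bound the number of generators of the integral Alexander module in terms of the maximal multiplicity of a singular point; if the singularities are simple, fifteen generators suffice in every degree. For the whole group, we obtain a bound in terms of the curvature of the curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and principal results}
Let $C\subset\PP^2$ be an irreducible complex curve of degree $d$. The coverings of the plane ramified at $C$ are governed by the group $\Pi=\pi_1(\PP^2\smallsetminus C)$, and it has been known since O.~Zariski~\cite{Zariski} that $\Pi$ is generated by $d$ meridians. Most groups that have been computed need far fewer generators.

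The usual way to measure the size of $\Pi$ is its Alexander module $A_C=\Pi'/\Pi''$, see A.~Libgober~\cite{Libgober}. The rational part of this module, \emph{i.e.}, the Alexander polynomial, is accessible to Hodge theory. For curves with nodes and cusps, J.~I.~Cogolludo and Libgober~\cite{CL} and R.~Kloosterman~\cite{Kloosterman} bounded the degree of this polynomial by a linear function of $d$. However, the Alexander polynomial misses the torsion of $A_C$ and, with it, many coverings. This was demonstrated by A.~Degtyarev~\cite{Degtyarev} in his work on Oka's conjecture: there are irreducible sextics with trivial Alexander polynomial that admit dihedral coverings. He also showed that an irreducible sextic with simple singularities has at most three independent dihedral coverings. His argument rests on $K3$-surfaces and is confined to degree six; in \cite{D.dihedral} and~\cite{D.module}, the torsion is studied for trigonal curves.

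In this paper, we obtain bounds that hold in all degrees and for all singularities, and that take the torsion into account. They are expressed in terms of the ratio
\[
\nu(C)=\frac{d^2}{d+d^*},
\]
where $d^*$ is the \emph{class} of $C$, \emph{i.e.}, the degree of the dual curve.

\begin{theorem}[see Theorem~\ref{solvable} for details]\label{main.1}
For any irreducible plane curve $C$, each finite solvable quotient of $\pi_1(\PP^2\smallsetminus C)$ is generated by $\lceil\nu(C)\rceil$ meridians.
\end{theorem}

\begin{theorem}[see Corollary~\ref{Alexander} and Theorem~\ref{bounded} for details]\label{main.2}
The Alexander module of an irreducible plane curve $C$ is generated by $\lfloor\nu(C)\rfloor$ elements. If all points of $C$ have multiplicity at most $m$, where $m\ge6$, it is generated by $84m$ elements.
\end{theorem}

\begin{theorem}[see Theorem~\ref{simple} for details]\label{main.3}
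Let $C$ be an irreducible plane curve, of any degree, with simple singularities. Then $A_C$ is generated by $15$ elements, each root of the Alexander polynomial has multiplicity at most $14$, and, for each odd prime $p$, at most $(p^{14}-1)/(p-1)$ Galois coverings of the plane with the dihedral group $\mathbb D_{2p}$ have $C$ as their ramification locus.
\end{theorem}

The ratio $\nu(C)$ cannot be lowered in general. For sextics with six, eight, and nine cusps and no other singular points, it equals $2$, $3$, and $4$, respectively. By~\cite{Degtyarev}, such sextics of torus type have quotients $(\ZZ/3\ZZ)^{\nu-1}\rtimes\ZZ/2\ZZ$, and these groups need $\nu$ generators. I make no claim that the constants $14$ and $84$ are sharp.

\subsection{Other results}
The three theorems are derived from one inequality for representations of $\Pi$ over finite fields, Theorem~\ref{modules}. Its simplest case says that a meridian $g$ acts on any nontrivial simple module $M$ so that $\dim M\le\nu(C)\dim(g-1)M$.

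The Hodge index theorem was applied to ramification curves in coverings by M.~V.~Nori~\cite{Nori} and Vik.~S.~Kulikov~\cite{Kulikov}. We follow the same plan, but attach a subspace of the module to each such curve, and we need the corresponding version of the index theorem, Theorem~\ref{index}. With complex coefficients, this version is T.~Mochizuki's Bogomolov--Gieseker inequality~\cite{Mochizuki} for the filtered local systems of C.~Simpson~\cite{Simpson}. With finite coefficients, we give a proof based on the harmonic maps to buildings of M.~Gromov and R.~Schoen~\cite{GS}. (Maps of logarithmic growth to buildings, with a different behaviour at infinity, are studied in~\cite{BDDM}.) The link with the class is the observation that a singular point of $C$ contributes to the index inequality no more than it does to the Pl\"ucker formula.

The argument does not reach the nonabelian chief factors of a finite group, and I do not know whether $\Pi$ itself is generated by $\lceil\nu(C)\rceil$ meridians. For the whole group, I can prove the following statement, in which $\nu(C)$ reappears for a different reason. Fix a Hermitian form on $\CC^3$, and let $\omega$ and $\omega^*$ be the pull-backs to the normalization of $C$ of the Fubini--Study forms of the plane and of the dual plane, so that $\int\omega=d$ and $\int\omega^*=d^*$. The function $k=\omega^*\!/\omega$ measures the curvature of $C$.

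\begin{theorem}\label{curvature}
The minimal number of meridians generating $\pi_1(\PP^2\smallsetminus C)$ does not exceed $\int_C(1+k)^{-1}\omega$.
\end{theorem}

By the Cauchy--Schwarz inequality, this integral is at least $\nu(C)$, the value that it would have if $k$ were constant.

\subsection{Contents of the paper}
The notation and the known results that we use are collected in \S\ref{S.tools}. The index theorem is proved in \S\ref{S.index} and applied to plane curves in \S\ref{S.curves}. In \S\ref{S.bounds}, we deduce the bounds that do not depend on the degree. Theorem~\ref{curvature} is proved in \S\ref{S.full}, which can be read separately.

\section{Preliminaries}\label{S.tools}

\subsection{Basic notation}\label{s.notation}
Throughout, $C$ is an irreducible plane curve of degree $d\ge2$. Its meridians form a single conjugacy class, which generates $\Pi$; their images in a quotient of $\Pi$ are also called meridians.

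For a point $P\in C$, let $m_P$ be the multiplicity, $\mu_P$ the Milnor number, and $\Pi_P$ the fundamental group of the complement of $C$ in a Milnor ball about $P$. This group is generated by $m_P$ meridians. The intersection index at $P$ of $C$ and a generic polar curve equals $\kappa_P=\mu_P+m_P-1$, see~\cite{Teissier}, and the Pl\"ucker formula reads
\begin{equation}\label{Plucker}
d+d^*=d^2-\sum_P\kappa_P .
\end{equation}
One has $\kappa_P\ge m_P(m_P-1)$, with equality for ordinary multiple points only.

The letter $\kk$ stands for a finite field, and all $\kk$-vector spaces are finite dimensional. If a group $K$ acts on such a space $V$, we put $[K,V]=\sum_{h\in K}(h-1)V$. It suffices to extend this sum over a set of generators of $K$.

The group $A_C$ is a module over $\Lambda=\ZZ[t]/(t^d-1)$, with $t$ acting by conjugation by a meridian. For a maximal ideal $\fm\subset\Lambda$, put
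\[
\ell_\fm(C)=\dim_{\Lambda/\fm}A_C/\fm A_C,\qquad \ell(C)=\max_\fm\ell_\fm(C).
\]
Since $\dim\Lambda=1$, Forster's theorem~\cite{Forster} implies that $A_C$ is generated by $\ell(C)+1$ elements. By Nakayama's lemma, the multiplicities of the roots of the Alexander polynomial do not exceed $\ell(C)$. If $d$ is even and $p$ is an odd prime, we abbreviate $\ell_p=\ell_{(p,t+1)}(C)$; the number of $\mathbb D_{2p}$-coverings ramified at $C$ is then $(p^{\ell_p}-1)/(p-1)$. If $d$ is odd, there are no such coverings.

\subsection{Filtrations}
Let $V$ be a $\kk$-vector space of dimension $n$. A \emph{filtration} is a function $\xi\colon V\smallsetminus0\to\RR$ such that all sets $\{\xi\ge s\}\cup0$ are subspaces. A basis $\{b_k\}$ \emph{splits} $\xi$ if each of these subspaces is spanned by a part of the basis. Any two filtrations have a common splitting basis, and the numbers
\[
\tr\xi=\sum_k\xi(b_k),\qquad \<\xi,\eta>=\sum_k\xi(b_k)\eta(b_k),\qquad|\xi|^2=\<\xi,\xi>
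\]
do not depend on its choice. The characteristic function $1_W$ of a subspace is a filtration. For two chains of subspaces and nonnegative coefficients, one has
\begin{equation}\label{bilinear}
\Bigl\langle\sum a_\alpha1_{W_\alpha},\sum a'_\beta1_{W'_\beta}\Bigr\rangle=\sum a_\alpha a'_\beta\dim(W_\alpha\cap W'_\beta).
\end{equation}

Let $\CN$ be the set of filtrations of trace zero, with the metric given by $\dist(\xi,\eta)^2=|\xi|^2+|\eta|^2-2\<\xi,\eta>$. It is the Euclidean cone over the spherical building of $V$, and hence a complete CAT$(0)$ space; we refer to~\cite{AB} for buildings. Its apartments correspond to the bases of $V$, and its closed chambers, finite in number, to the complete flags. For $a,a'\ge0$, the combination $a\xi+a'\eta$ is formed in any apartment containing $\xi$ and $\eta$.

Denote by $\lambda(\eta)\in\RR^n$ the vector of the numbers $\eta(b_k)$ in nonincreasing order. Given a chamber $\fc$, put $\lambda_\fc(\xi)=(\xi(b_1),\ldots,\xi(b_n))$, where the ordered basis $\{b_k\}$ splits $\xi$ and is adapted to the flag $\fc$. This is the standard retraction onto an apartment. It preserves norms and does not increase distances. Thus,
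\begin{equation}\label{retraction}
\begin{gathered}
|\lambda_\fc(\xi)|=|\xi|,\qquad
\<\lambda_\fc(\xi),\lambda_\fc(\xi')>\ge\<\xi,\xi'>,\\
\<\lambda_\fc(\xi),\lambda(\eta)>=\<\xi,\eta>\quad\text{for $\eta\in\fc$}.
\end{gathered}
\end{equation}
In particular, the function $\<\xi,\,\cdot\,>$ is linear on each chamber and $|\xi|$-Lipschitz.

\subsection{Harmonic maps}
Let $\Omega$ be a relatively compact domain with smooth nonempty boundary in a K\"ahler surface $(X,\omega)$. We normalize $\dc$ so that $\dd\dc\log|z|$ is the Dirac measure, and we scale the volume element so that the integral of a scalar product $\dd f\cdot\dd f'$ is that of $\dd f\wedge\dc f'\wedge\omega$. For a locally Lipschitz map $u\colon\Omega\to\CN$, put $(\lambda_1,\ldots,\lambda_n)=\lambda\circ u$. Then, almost everywhere, the energy density of $u$ is $|\dd u|^2=\sum|\dd\lambda_k|^2$, and the $(1,1)$-part of the induced metric is represented by the form
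\[
\Theta_u=\sum_k\dd\lambda_k\wedge\dc\lambda_k .
\]
The energy of $u$ is denoted by $E(u)$.

\begin{theorem}[{see Korevaar, Schoen \cite[\S\S2.2, 2.4]{KS}}]\label{Dirichlet}
For a Lipschitz map $u_0\colon\bar\Omega\to\CN$, there is a unique energy minimizing map $u$ with the same boundary values. It is locally Lipschitz in $\Omega$, and the function $\rho=\dist(u,u_0)$ lies in $W^{1,2}_0(\Omega)$ and satisfies $\int|\dd\rho|^2\le2(E(u_0)-E(u))$.\qed
\end{theorem}

The last inequality is the convexity estimate for the midpoint map of $u$ and $u_0$, used in \cite[\S2.2]{KS} to prove the uniqueness. Up to scaling, a ball about the origin in $\CN$ is isometric to a convex subset of the Bruhat--Tits building of $SL_n$ over $\kk((s))$. Hence, the following regularity theorem applies.

\begin{theorem}[{see Gromov, Schoen \cite[Theorem 6.4]{GS}}]\label{regularity}
Outside a closed set $\mathcal S$ of Hausdorff codimension at least two, a minimizing map $u$ is locally an ordinary harmonic map to a flat. On each compact subdomain, there are Lipschitz functions $0\le\psi_j\le1$, vanishing near $\mathcal S$ and tending to $1$ off $\mathcal S$, such that $\int|\nabla\dd u|\,|\dd\psi_j|\to0$.\qed
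\end{theorem}

The next lemma is a weak form of the Bochner formula in \cite[\S7]{GS}.

\begin{lemma}\label{Bochner}
If $u$ is minimizing, then $\int\Theta_u\wedge\dd\dc\chi\ge0$ for each smooth function $\chi\ge0$ with compact support in $\Omega$.
\end{lemma}

\begin{proof}
Off $\mathcal S$, write $u=(u_k)$ in local orthonormal coordinates in a flat. The forms $\dd\dc u_k$ are primitive; hence $\dd\dc\Theta_u=-\sum(\dd\dc u_k)^2$ is a positive constant multiple of $q^2\omega^2$, where $q^2=\sum|\dd\dc u_k|^2$. On compact subsets of $\Omega$, one has $|\dc\Theta_u|=O(q)$. Now, Theorem~\ref{regularity} gives
\begin{equation}\label{parts}
0\le\int\psi_j\chi\,\dd\dc\Theta_u=-\int\psi_j\,\dd\chi\wedge\dc\Theta_u+o(1).
\end{equation}
With $\chi^2$ instead of $\chi$, this identity and the Cauchy--Schwarz inequality show that $q\in L^2_{\rm loc}(\Omega)$. Therefore, we can pass to the limit in \eqref{parts} and obtain $\int\dc\chi\wedge\dd\Theta_u\ge0$. It remains to integrate by parts once more. This is legitimate because $\Theta_u$ is locally bounded and $\mathcal S$, having zero three-dimensional measure, admits cut-off functions $\psi$ with $\int|\dd\psi|$ arbitrarily small.
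\end{proof}

\subsection{Singularities}
We need two consequences of the Bogomolov--Miyaoka--Yau inequality. For a simple singular point $P$, let $\Gamma_P\subset SL_2(\CC)$ be the finite group of the same type, and put $\varepsilon_P=\mu_P+1-1/|\Gamma_P|$.

\begin{lemma}\label{Miyaoka}
If all singular points of $C$ are simple, then $\sum\varepsilon_P<\frac56d^2$ and $\sum\mu_P<\frac34d^2$.
\end{lemma}

\begin{proof}
We can assume that $d\ge3$. Squaring generic homogeneous coordinates, pull $C$ back to a curve of degree $2d$ with four copies of each singular point. The minimal resolution of the double plane ramified at this curve has nef canonical class, $c_2-\frac13c_1^2=\frac{10}3d^2-2d$, and $h^{1,1}=3d^2-3d+2$. One has $4\sum\varepsilon_P\le c_2-\frac13c_1^2$ by Y.~Miyaoka~\cite{Miyaoka}, and $4\sum\mu_P<h^{1,1}$.
\end{proof}

\begin{lemma}\label{Langer}
Assume that $m\ge6$, $d\ge3m$, and $m_P\le m$ for all $P$. Then $d^2\le3md^*+\frac34\sum m_P^2$, where the sum runs over the singular points other than ordinary cusps.
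\end{lemma}

\begin{proof}
For $\alpha=1/m$, the pair $(\PP^2,\alpha C)$ is log canonical and $K+\alpha C$ is $\mathbb Q$-effective. Under these hypotheses, A.~Langer~\cite{Langer} proved that
\[
\sum_P3\bigl(\alpha(\mu_P-1)+1-e_{\rm orb}(P;\alpha C)\bigr)\le(3\alpha-\alpha^2)d^2-3\alpha d.
\]
He also showed that the local orbifold Euler number $e_{\rm orb}(P;\alpha C)$ is at most $(1-\alpha m_P/2)^2$, and that it equals $1-2\alpha$ for an ordinary cusp if $\alpha\le1/6$. Substitute these values and use \eqref{Plucker}.
\end{proof}

\section{The index theorem}\label{S.index}

\subsection{The statement}
Let a finite group $G$ act on a connected nonsingular projective surface $Y$ and on a $\kk$-vector space $V$ of dimension $n$. Let $D=\bigcup D_i\subset Y$ be an invariant divisor with simple normal crossings, and assume that a filtration $\xi_i$ of $V$ is assigned equivariantly to each component $D_i$.

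\begin{theorem}\label{index}
Assume that, for some invariant nef class $H$ and each submodule $W\ne0,V$, one has
\begin{equation}\label{stability}
\sum_i(D_i\cdot H)\<\xi_i,1_W><\frac{\dim W}{n}\sum_i(D_i\cdot H)\tr\xi_i .
\end{equation}
Then
\[
\sum_{i,j}\<\xi_i,\xi_j>\,D_i\cdot D_j\le\frac1n\Bigl(\sum_i(\tr\xi_i)D_i\Bigr)^2 .
\]
\end{theorem}

The proof occupies the rest of this section. Neither the hypothesis nor the conclusion changes if constants are added to the $\xi_i$; thus, we assume that $\xi_i\in\CN$. Since there are finitely many submodules, we can perturb $H$ and assume that it is the class of an invariant K\"ahler form $\omega_0$. Up to a constant, an invariant filtration is a nonnegative combination of the functions $1_W$ for a chain of submodules. Hence, \eqref{stability} provides a number $a>0$ such that
\begin{equation}\label{gap}
\sum_i(D_i\cdot H)\<\xi_i,\eta>\le-a|\eta|\quad\text{for each invariant $\eta\in\CN$}.
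\end{equation}

\subsection{The metric}
Let $Y^\circ=Y\smallsetminus D$. Choose, equivariantly, functions $h_i=-\log\|s_i\|$, where $s_i$ is the canonical section of $\mathcal O(D_i)$ and the norm is a smooth Hermitian metric. On $Y^\circ$ one has $\dd\dc h_i=\theta_i$, where $\theta_i$ is a smooth form on $Y$ in the class of $D_i$. Adding a large constant, we can assume that $h_i\ge1$ and that the form $\omega'=\omega_0-\sum\theta_i/h_i$ lies between $\frac34\omega_0$ and $2\omega_0$. We equip $Y^\circ$ with the K\"ahler form
\[
\omega=\omega_0-\sum_i\dd\dc\log h_i=\omega'+\sum_ih_i^{-2}\,\dd h_i\wedge\dc h_i,
\]
cf.~\cite{CG}. The $L^2$-norms over $Y^\circ$ and over a subset $K$ are denoted by $\|\cdot\|_2$ and $\|\cdot\|_{2,K}$.

\begin{lemma}\label{metric}
The metric $\omega$ has the following properties.
\begin{enumerate}
\item\label{m.1} Its volume is finite, $|\theta_i|=O(1)$, $|\dd h_i|=O(h_i)$, and $\int\theta_i\wedge\omega=D_i\cdot H$.
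\item\label{m.2} For $i\ne j$, the integral of $h_i^2$ over $\{h_i\le2t,\ h_j\ge t\}$ is bounded as $t\to\infty$.
\item\label{m.3} For $i\ne j$, the function $\dd h_i\cdot\dd h_j$ is integrable.
\item\label{m.4} There are a compact set $K_0\subset Y^\circ$ and a constant $c$ such that $\|\rho\|_2\le c(\|\dd\rho\|_2+\|\rho\|_{2,K_0})$ for each compactly supported function $\rho\in W^{1,2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a point of $D$, the metric is comparable with a product in which each branch $D_i$ contributes a Poincar\'e cusp, with the area element $h_i^{-2}\dd h_i\wedge\dc h_i$, and the remaining factor, if any, is Euclidean. Besides, the current $\dd\dc\log h_i$ has no mass on $D_i$. This gives \eqref{m.1} and~\eqref{m.2}.

In the product $\dd h_i\wedge\dc h_j\wedge\omega$, the $i$-th and $j$-th singular terms of $\omega$ drop out. The rest is bounded by a constant multiple of the integrable form
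\[
\|s_i\|^{-1}\|s_j\|^{-1}\Bigl(1+\sum_{k\ne i,j}\|s_k\|^{-2}h_k^{-2}\Bigr)\omega_0^2 .
\]

For \eqref{m.4}, note that $\phi=\sum\log h_i$ has bounded gradient and $-\dd\dc\phi=\omega-\omega_0$. Both eigenvalues of $\omega_0$ with respect to $\omega$ are at most $\frac43$, and one of them tends to zero near $D$. Hence, the trace of $\omega-\omega_0$ is at least $\frac12$ outside a compact set $K_0$. The claim follows from
\[
\int\rho^2(\omega-\omega_0)\wedge\omega=2\int\rho\,\dd\rho\cdot\dd\phi=O(\|\rho\|_2\|\dd\rho\|_2).\qedhere
\]
\end{proof}

\subsection{The energy estimate}
Fix $t_0$ so large that, at each point, at most two of the functions $h_i$ exceed $t_0$. Then the formula
\[
u_0=\sum_i\max\{h_i-t_0,0\}\,\xi_i
\]
defines an equivariant locally Lipschitz map $Y^\circ\to\CN$. For an invariant relatively compact domain $\Omega\subset Y^\circ$ with smooth boundary, let $u$ and $\rho$ be given by Theorem~\ref{Dirichlet}. Being unique, $u$ is equivariant.

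Choose measurably a chamber $\fc(x)\ni u(x)$, and put $v_i(x)=\lambda_{\fc(x)}(\xi_i)\in\RR^n$. By \eqref{retraction}, almost everywhere
\begin{equation}\label{vectors}
|v_i|=|\xi_i|,\qquad\<v_i,v_j>\ge\<\xi_i,\xi_j>,\qquad\dd\<\xi_i,u>=\<v_i,\dd\lambda(u)>.
\end{equation}
Consider the $\RR^n$-valued $1$-form
\[
\beta=\dd\lambda(u)-\sum_iv_i\,\dd h_i .
\]
We extend $\beta$ and $\rho$ by zero outside $\Omega$.

\begin{lemma}\label{energy}
The norm $\|\beta\|_2$ is bounded uniformly over all sufficiently large domains $\Omega$.
\end{lemma}

\begin{proof}
Below, $c$ denotes various constants independent of $\Omega$. For a map $w$ to $\CN$, put
\[
e(w)=|\dd w|^2-2\sum_i\dd h_i\cdot\dd\<\xi_i,w>+\sum_i|\xi_i|^2|\dd h_i|^2 .
\]
Modulo bounded multiples of the products $\dd h_i\cdot\dd h_j$ with $i\ne j$, the function $e(u)$ equals $|\beta|^2$, see \eqref{vectors}, whereas $e(u_0)$ equals the sum of the terms $|\xi_i|^2|\dd h_i|^2$ with $h_i\le t_0$. By Lemma~\ref{metric}\eqref{m.1} and~\eqref{m.3}, one has $\|\beta\|_2^2\le\int_\Omega e(u)+c$ and $\int_\Omega e(u_0)\le c$.

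Let $\delta=E(u_0)-E(u)\ge0$ and $f_i=\<\xi_i,u>-\<\xi_i,u_0>$. The functions $f_i$ lie in $W_0^{1,2}(\Omega)$, and $|f_i|\le c\rho$. Integrating $e(u)-e(u_0)$ by parts, we get
\begin{equation}\label{balance}
\|\beta\|_2^2+\delta\le c+2\sum_i\int f_i\,\theta_i\wedge\omega .
\end{equation}

Take a small number $\tau>0$ and a connected invariant compact domain $K\supset K_0$, with smooth boundary, whose complement has volume at most $\tau^2$. Assume that $\Omega\supset K$. Constants that depend on $K$ are denoted by $c_K$. Let $\eta\in\CN$ be the point minimizing $\|\dist(u,\eta)\|_{2,K}$. In a CAT$(0)$ space, this point is unique; hence, it is invariant. The Poincar\'e inequality on $K$ gives
\[
\|\dist(u,\eta)\|_{2,K}\le c_K\|\dd u\|_{2,K}\le c_K(1+\|\beta\|_2).
\]
On $K$, one has $|f_i-\<\xi_i,\eta>|\le c\dist(u,\eta)+c_K$. Therefore, by \eqref{gap}, the contribution of $K$ to the sum in \eqref{balance} is at most
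\[
-a|\eta|+c\tau^2|\eta|+c_K(1+\|\beta\|_2).
\]
The contribution of the complement of $K$ is at most $c\tau\|\rho\|_2$. In view of Lemma~\ref{metric}\eqref{m.4} and Theorem~\ref{Dirichlet}, this does not exceed
\[
c\tau\bigl(\sqrt\delta+|\eta|\bigr)+c_K(1+\|\beta\|_2).
\]
Now fix $\tau$ so small that the total coefficient of $|\eta|$ is negative. Then \eqref{balance} becomes $\|\beta\|_2^2+\delta\le c_K(1+\|\beta\|_2+\sqrt\delta)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{index}}
For $t=2^j$, the sets $A_t=\{t<\max h_i\le2t\}$ are pairwise disjoint, and $\Omega$ can be chosen to contain the closures of as many of them as we wish. By Lemma~\ref{energy}, there is a sequence of pairs $(\Omega,t)$ such that
\[
t\to\infty,\qquad\{\max h_i\le2t\}\subset\Omega,\qquad\|\beta\|_{2,A_t}\to0 .
\]
Fix a smooth nonincreasing function $\chi_0$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi=\prod_i\chi_0(h_i/t)$. Then
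\begin{equation}\label{cutoff}
\dd\dc\chi=\sum_k\chi_k\theta_k+\sum_{k,l}\chi_{kl}\,\dd h_k\wedge\dc h_l,
\end{equation}
where the subscripts of $\chi$ indicate derivatives with respect to the $h_k$. All coefficients vanish outside $A_t$, one has $\chi_k=O(t^{-1})$ and $\chi_{kl}=O(t^{-2})$, and $\chi_{kl}$ vanishes unless $h_k,h_l\ge t$. Furthermore, $\chi_{kl}\ge0$ for $k\ne l$.

By Lemma~\ref{metric}\eqref{m.1}, the forms $\dd\dc\chi$ are uniformly bounded. The norms $\|\dd h_i\wedge\dd\dc\chi\|_2$ are bounded as well. Indeed, the terms $\chi_k\,\dd h_i\wedge\theta_k$ are bounded pointwise; a term $\chi_{kl}\,\dd h_i\wedge\dd h_k\wedge\dc h_l$ vanishes if $k=i$, and otherwise it is $O(h_i)$ and Lemma~\ref{metric}\eqref{m.2} applies. Hence, when $\dd\lambda(u)=\sum v_i\,\dd h_i+\beta$ is substituted into Lemma~\ref{Bochner}, all terms containing $\beta$ tend to zero, and we obtain
\begin{equation}\label{limit}
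0\le\sum_{i,j}\int\<v_i,v_j>\,\Phi_{ij}+o(1),\quad\text{where }\Phi_{ij}=\dd h_i\wedge\dc h_j\wedge\dd\dc\chi .
\end{equation}
By the Stokes formula, $\int\Phi_{ij}=-\int\chi\,\theta_i\wedge\theta_j\to-D_i\cdot D_j$.

We claim that, for $i\ne j$, the positive part of $\Phi_{ij}$ has mass $O(t^{-1})$. The first sum in \eqref{cutoff} contributes $O(t^{-1})$, as the forms $\dd h_i\wedge\dc h_j\wedge\theta_k$ are integrable. A term
\[
\chi_{kl}\,\dd h_i\wedge\dc h_j\wedge\dd h_k\wedge\dc h_l
\]
vanishes if $k=i$ or $l=j$, and it is nonpositive if $(k,l)=(j,i)$. In all other cases, at most one index occurs twice among $i,j,k,l$. Then the integral of $(\|s_i\|\|s_j\|\|s_k\|\|s_l\|)^{-1}\omega_0^2$ over $A_t$ is $O(t)$, and the term has mass $O(t^{-1})$.

According to \eqref{vectors}, the difference $\<v_i,v_j>-\<\xi_i,\xi_j>$ is bounded and nonnegative, and it vanishes for $i=j$. Thus, \eqref{limit} remains true with $\<\xi_i,\xi_j>$ in place of $\<v_i,v_j>$. In the limit, it becomes $\sum\<\xi_i,\xi_j>D_i\cdot D_j\le0$.\qed

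\section{Curves with arbitrary singularities}\label{S.curves}

\subsection{The statements}
Let $g\in\Pi$ be a meridian, and let $V$ be a $\kk[\Pi]$-module. Put
\[
n=\dim V,\qquad r=\dim(g-1)V,\qquad w_P=\dim[\Pi_P,V]\quad\text{for $P\in C$},
\]
so that $r\le w_P\le m_Pr$.

\begin{definition}
The module $V$ is called \emph{stable} if $r>0$ and each submodule $W\ne0,V$ satisfies $n\dim(W\cap(g-1)V)<r\dim W$. The \emph{defect} of a singular point $P$ with respect to $V$ is the nonnegative number
\[
\sigma_P=\begin{cases}\kappa_P,&\text{if $w_P=r$},\\ rm_P^2/w_P-m_P,&\text{otherwise}.\end{cases}
\]
\end{definition}

\begin{theorem}\label{modules}
For a stable module $V$, one has
\[
\frac{r}{n}\,d^2\ge d+d^*+\sum_P\sigma_P .
\]
In particular, $n\le\nu(C)\,r$.
\end{theorem}

For a module $M$, denote by $Z(M)$ the space of \emph{parabolic} cocycles, \emph{i.e.}, crossed homomorphisms $z\colon\Pi\to M$ with $z(g)\in(g-1)M$. This condition does not depend on the choice of the meridian.

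\begin{corollary}\label{cocycles}
If $M$ is a nontrivial simple $\kk[\Pi]$-module, then $\dim Z(M)\le\nu(C)\dim(g-1)M$.
\end{corollary}

\begin{corollary}\label{Alexander}
One has $\ell(C)+1\le\nu(C)$.
\end{corollary}

\begin{theorem}\label{solvable}
Let $G$ be a finite quotient of $\Pi$, and let $N\subset G$ be a solvable normal subgroup. If $s\ge\nu(C)$ is an integer, then any $s$ meridians generating $G/N$ lift to $s$ meridians generating $G$.
\end{theorem}

Theorem~\ref{main.1} is the case $N=G$.

\subsection{The proofs}

\begin{proof}[Proof of Theorem~\ref{modules}]
Project the plane from a generic point $O$. Let $B\to\PP^1$ be the Galois closure of the resulting covering of $\PP^1$ by the normalization of $C$, and let $e$ be its degree. Blow $O$ up and pull the ruled surface obtained back to $B$. The result is a nonsingular ruled surface $\Sigma\to B$ with a map $\Sigma\to\PP^2$ of degree $e$. The preimage of $C$ consists of $d$ distinct sections $C_1,\ldots,C_d$, and their meridians are mapped to meridians of $C$.

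Blow up common points of the sections until they become disjoint. Let $S$ be the resulting surface, $\tilde C\subset S$ the union of the sections, and $L$ the pull-back of a line. For each centre $Q$, possibly infinitely near, let $m_Q\ge2$ be the number of sections through $Q$, and let $\CE_Q\subset S$ be the total transform of its exceptional curve. The classes $\CE_Q$ are pairwise orthogonal, of square $-1$, and
\begin{equation}\label{classes}
\tilde C+\sum_Qm_Q\CE_Q\sim dL,\qquad L^2=e .
\end{equation}
We write $Q\to P$ if $Q$ lies over the point $P\in C$. Let $P$ be singular. If the sections are given by $y=y_j$, the equation of the polar curve of $C$ restricts to $\prod_{j\ne i}(y_i-y_j)$ on $C_i$. Hence, by the projection formula,
\begin{equation}\label{polar}
\sum_{Q\to P}m_Q(m_Q-1)=e\kappa_P .
\end{equation}
Moreover, at least $e$ of the centres $Q\to P$ have $m_Q=m_P$. Indeed, the line $OP$ is not tangent to $C$ at $P$. Therefore, over a point of $B$ that lies above this line and has ramification index $e'$, the $m_P$ sections through the preimage of $P$ have pairwise contact of order at least $e'$.

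Let $G$ be the image of $\Pi$ in $GL(V)$. Pull the corresponding $G$-covering back to $S$. It remains connected, since a generic line through $O$ carries generators of $\Pi$, and it is unramified outside the normal crossing divisor $\tilde C\cup\bigcup\CE_Q$. Let $\varphi\colon Y\to S$ be an equivariant resolution of its normalization, such that the preimage $D$ of this divisor has simple normal crossings.

We assign a subspace of $V$ to each connected component of the divisors $\varphi^*\tilde C$ and $\varphi^*\CE_Q$; the components are taken with their multiplicities. The local fundamental group at a normal crossing is abelian, and so a connected component $R$ of $\varphi^*\tilde C$ has a well defined meridian $g_R\in G$. Put $W_R=(g_R-1)V$. For a connected component $Z$ of $\varphi^*\CE_Q$, let $W_Z$ be the sum of the spaces $W_R$ over all $R$ that meet $Z$. The components $Z$ over a given centre $Q$ are permuted transitively by $G$; denote by $w_Q$ the common dimension of the spaces $W_Z$. Then
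\begin{equation}\label{ranks}
r\le w_Q\le m_Qr,\qquad w_Q\le w_P\quad\text{for $Q\to P$}.
\end{equation}
To see this, note that $Q$ lies on a section, so that the projection to $B$ is a submersion at $Q$. Remove the sections and the fibre through $Q$ from a suitable small bidisc about $Q$. What remains is fibred over a punctured disc, with the fibre a disc with $m_Q$ punctures. The fundamental group of this fibre is a normal subgroup; hence, it contains all local meridians of the sections. Thus, the elements $g_R$ defining $W_Z$ lie in a subgroup of $G$ generated by $m_Q$ meridians. They also lie in a conjugate of the image of $\Pi_P$, as the bidisc is mapped to a Milnor ball about $P$.

Whenever two of the divisors $R$, $Z$ meet, the corresponding subspaces are nested. Indeed, distinct $R$ are disjoint, and $W_R\subset W_Z$ if $R$ meets $Z$. If $Z$ meets $Z'$, then one of the divisors $\CE_Q$, $\CE_{Q'}$ contains the other, and the same holds for the supports of $Z$ and $Z'$. Put $x_Q=rm_Q/w_Q$. For each irreducible component $D_i$ of $D$, we obtain a filtration
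\[
\xi_i=\sum_R(\operatorname{ord}_{D_i}R)\,1_{W_R}+\sum_Qx_Q\sum_{Z\subset\varphi^*\CE_Q}(\operatorname{ord}_{D_i}Z)\,1_{W_Z},
\]
and this assignment is equivariant. Let $H=\varphi^*L$. One has $Z\cdot H=0$, and all meridians are conjugate. Hence, in view of \eqref{bilinear}, hypothesis \eqref{stability} amounts to the stability of $V$, and Theorem~\ref{index} applies.

Let us compute both sides of its conclusion. By \eqref{classes},
\[
\sum_i(\tr\xi_i)D_i=\varphi^*\Bigl(r\tilde C+\sum_Qx_Qw_Q\CE_Q\Bigr)\sim rd\,H,
\]
so that the right hand side is $|G|\,er^2d^2/n$. On the left hand side, use \eqref{bilinear}. Only pairs of divisors that meet contribute, and for such a pair the intersection of the two subspaces is the smaller one. In particular, the total contribution of an ordered pair of centres is $|G|\,x_Qx_{Q'}\min\{w_Q,w_{Q'}\}\,\CE_Q\cdot\CE_{Q'}$, which vanishes if $Q\ne Q'$. Therefore, the left hand side, divided by $|G|$, equals
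\[
r\tilde C^2+\sum_Q(2rx_Qm_Q-x_Q^2w_Q)=r\Bigl(ed^2-\sum_Qm_Q^2\Bigl(1-\frac r{w_Q}\Bigr)\Bigr).
\]
We arrive at the inequality
\[
\frac rn\,d^2\ge d^2-\sum_{P\in C}c_P,\quad\text{where }
c_P=\frac1e\sum_{Q\to P}m_Q^2\Bigl(1-\frac r{w_Q}\Bigr).
\]

If $w_P=r$, in particular, if $P$ is nonsingular, then $c_P=0$ by \eqref{ranks}. Otherwise, write
\[
m_Q^2\Bigl(1-\frac r{w_Q}\Bigr)=m_Q(m_Q-1)-\Bigl(\frac{rm_Q^2}{w_Q}-m_Q\Bigr).
\]
By \eqref{ranks}, the last bracket is always nonnegative, and it is at least $\sigma_P$ if $m_Q=m_P$. Now \eqref{polar} shows that $c_P\le\kappa_P-\sigma_P$ for each singular point, and it remains to apply \eqref{Plucker}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cocycles}]
The coboundary map $\partial\colon M\to Z(M)$ is injective, and the standard action of $h\in\Pi$ on cocycles is given by $(h-1)z=\partial(z(h))$. Thus, $Z(M)$ is a $\Pi$-module, and $h$ fixes $z$ if and only if $z(h)=0$. Since $M$ is simple, each nonzero submodule of $Z(M)$ contains $\partial M$. Since the cocycles are parabolic, $Z(M)=\partial M+Z(M)^g$.

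Let $V$ be the dual module $Z(M)^*$. Then $(g-1)V$ is the annihilator of $Z(M)^g$, and $r=\dim(g-1)M>0$. Each proper submodule of $V$ annihilates $\partial M$ and, hence, meets $(g-1)V$ trivially. Thus, $V$ is stable, and Theorem~\ref{modules} applies.
\end{proof}

Note that, for this module $V$, the number $w_P$ is the rank of the restriction map $Z(M)\to Z^1(\Pi_P,M)$.

\begin{proof}[Proof of Corollary~\ref{Alexander}]
Let $\kk=\Lambda/\fm$, and let $\zeta\in\kk$ be the image of $t$. If $\zeta=1$, then $\ell_\fm(C)=0$, since $\Pi/\Pi'$ is cyclic; note that $\nu(C)\ge1$. Otherwise, let $M=\kk$, with the meridians acting by $\zeta$. All cocycles are parabolic, and the cohomology of $\Pi/\Pi'$ with coefficients in $M$ vanishes. Hence, $H^1(\Pi,M)=\Hom_\Lambda(A_C,M)$ and $\dim Z(M)=\ell_\fm(C)+1$. Theorem~\ref{modules}, applied to $V=Z(M)^*$, gives
\begin{equation}\label{rank.one}
\frac{d^2}{\ell_\fm(C)+1}\ge d+d^*+\sum_P\sigma_P=d^2-\sum_P(\kappa_P-\sigma_P).\qedhere
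\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{solvable}]
We adapt W.~Gasch\"utz's count of complements~\cite{Gaschutz}. By induction, we can assume that $N$ is a minimal normal subgroup, hence a simple $\mathbb F_p[G]$-module. Lift the given meridians to some meridians $g_1,\ldots,g_s\in G$, and let $K$ be the subgroup that they generate, so that $NK=G$. If $N$ is central, then $K$ is normal; as it contains a meridian, $K=G$.

Otherwise, let $r=\dim(g-1)N$. The $N$-conjugates of $g_i$ are the $p^r$ elements $xg_i$ with $x\in(g_i-1)N$. This gives $p^{rs}$ collections of meridians lifting the given one. Suppose that none of them generates $G$. Then, by the minimality of $N$, each generates a complement to $N$; in particular, $G=N\rtimes K$. Distinct collections generate distinct complements, and these complements are the graphs of cocycles $G/N\to N$, which are parabolic by construction. There is yet another parabolic cocycle, namely, $G\to N$, $xh\mapsto x$ for $x\in N$, $h\in K$: it vanishes on $g_1$ and does not factor through $G/N$. Thus, $\dim Z(N)>rs\ge\nu(C)\,r$, contradicting Corollary~\ref{cocycles}.
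\end{proof}

\begin{remark}
The ramification locus of a generic projection of a nonsingular surface of degree $q\ge3$ in $\PP^3$ has $d=q(q-1)$ and $d^*=q(q-1)^2$, so that $\nu=q-1$. Its group is the braid group on $q$ strings modulo its centre, see B.~Moishezon~\cite{Moishezon}, and it needs exactly $q-1$ meridians. For the reflection representation of the symmetric group, in characteristic greater than $q$, Theorem~\ref{modules} turns into an equality.
\end{remark}

\section{Curves with restricted singularities}\label{S.bounds}

In this section, we fix a maximal ideal $\fm\not\ni t-1$, and the symbols $\zeta$, $M$, $w_P$, and $\sigma_P$ refer to the proof of Corollary~\ref{Alexander}. Thus, $r=1$ and $w_P\le\dim Z^1(\Pi_P,M)$.

\subsection{Simple singularities}

\begin{lemma}\label{local}
One has $\sigma_P=2$ if $P$ is a node, $\sigma_P\ge\frac32$ if $P$ is of type $\bD$ or $\bE$, and $\sigma_P\ge\frac43$ if $P$ is an ordinary quadruple point.
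\end{lemma}

\begin{proof}
In each case, it suffices to show that $w_P\le m-1$, where $m=m_P$. Except for type $\bE$, one of the branches at $P$ is smooth and transversal to the others. Then $\Pi_P$ is generated by meridians $g_1,\ldots,g_m$ such that $g_m$ commutes with $g_1\cdots g_{m-1}$. For a cocycle $z$, this gives the linear relation
\[
(\zeta-1)\,z(g_1\cdots g_{m-1})=(\zeta^{m-1}-1)\,z(g_m),
\]
in which $z(g_1)$ has a nonzero coefficient. For type $\bE$, the group $\Pi_P$ has two generators: the links of $\bE_6$ and $\bE_8$ are torus knots, and the exterior of the link of $\bE_7$ is a cable space.
\end{proof}

\begin{theorem}\label{simple}
If all singular points of $C$ are simple, then $\ell(C)\le14$. If, in addition, $d$ is even, then $\ell_p\le6$ for $p\ge5$ and $\ell_p\le3$ for $p\ge17$.
\end{theorem}

\begin{proof}
By Lemma~\ref{local}, the difference $\kappa_P-\sigma_P$ vanishes for a node, and it is at most $\mu_P+\frac12\le\varepsilon_P$ for a point of type $\bD$ or $\bE$. For a point of type $\bA_{q-1}$, one has
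\begin{equation}\label{type.A}
\kappa_P=q=\frac{q^2}{q^2-1}\,\varepsilon_P=\frac q{q-1}\,\mu_P .
\end{equation}
Thus, $\kappa_P-\sigma_P\le\frac98\varepsilon_P$ in all cases. By Lemma~\ref{Miyaoka}, the right hand side of \eqref{rank.one} exceeds $d^2/16$, and $\ell_\fm(C)+1\le15$.

Let $\fm=(p,t+1)$, $p\ge5$. Then $\dim Z^1(\Pi_P,M)-1$ is the $p$-rank of the first homology of the double covering of $S^3$ ramified at the link of $P$, \emph{i.e.}, of the discriminant group of the corresponding root system. Hence, $w_P=1$ and $\sigma_P=\kappa_P$ unless $P$ is of type $\bA_{q-1}$ with $p\mid q$. By \eqref{type.A} and Lemma~\ref{Miyaoka}, the right hand side of \eqref{rank.one} exceeds $(1-\frac{25}{24}\cdot\frac56)d^2>d^2/8$. For $p\ge17$, it also exceeds $(1-\frac{17}{16}\cdot\frac34)d^2>d^2/5$.
\end{proof}

\begin{corollary}
If all singular points of $C$ are double points other than nodes, then each finite solvable quotient of $\Pi$ is generated by $16$ meridians.
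\end{corollary}

\begin{proof}
By \eqref{Plucker}, \eqref{type.A}, and Lemma~\ref{Miyaoka}, one has $\nu(C)<16$.
\end{proof}

\begin{remark}
For a curve with nodes and ordinary cusps only, \eqref{rank.one} says that the number of cusps is at least $\frac{\ell}{\ell+1}\cdot\frac{d^2}3$, where $\ell=\ell(C)$. For $d=6$ and $\ell=1,2,3$, this gives $6$, $8$, and $9$ cusps, the thresholds found in~\cite{Degtyarev}. For $d=12$ and $\ell=4$, it gives $39$ cusps, as in the curve with the Alexander polynomial $(t^2-t+1)^4$ constructed in~\cite{CL}.
\end{remark}

\subsection{Singularities of bounded multiplicity}

\begin{theorem}\label{bounded}
Assume that all points of $C$ have multiplicity at most $m$, where $m\ge6$. Then $\ell(C)+1\le84m$. If, in addition, $C$ has no ordinary double, triple, or quadruple points, then $\nu(C)\le84m$.
\end{theorem}

\begin{proof}
If $d<3m$, both statements follow from $\ell(C)+1\le\nu(C)\le d$. Assume that $d\ge3m$. If a singular point $P$ is neither an ordinary cusp nor an ordinary point of multiplicity at most four, then $\frac34m_P^2\le\frac{27}{28}\kappa_P$. Indeed, $\kappa_P\ge4$, $7$, $13$ for $m_P=2$, $3$, $4$, respectively, and $\kappa_P\ge\frac45m_P^2$ for $m_P\ge5$. Since $\sum\kappa_P<d^2$, Lemma~\ref{Langer} gives $d^2/28\le3md^*$ under the hypotheses of the second statement, which is thus proved.

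For the ordinary points of multiplicity $2$, $3$, $4$, the difference $\frac34m_P^2-\frac{27}{28}\kappa_P$ equals $\frac{15}{14}$, $\frac{27}{28}$, $\frac37$, respectively; by Lemma~\ref{local}, it is less than $\sigma_P$. Hence, in general, $d^2/28\le3md^*+\sum\sigma_P$, and the first statement follows from \eqref{rank.one}.
\end{proof}

\section{The whole group}\label{S.full}

We count the local minima of a distance function on $C$ and average over its centre, as in J.~Milnor's estimate~\cite{Milnor} of the crookedness of a knot by its total curvature.

\subsection{Local minima}
For $x\in\PP^2$, denote by $N(x)$ the number of nondegenerate local minima of the Fubini--Study distance from $x$ on the nonsingular part of $C$.

\begin{lemma}\label{Morse}
For almost all $x$, the group $\Pi$ is generated by $N(x)$ meridians.
\end{lemma}

\begin{proof}
In the affine chart $\CC^2$ with the origin $x$ and the line at infinity $x^\perp$, the distance from $x$ is an increasing function of the Euclidean norm. For almost all $x$, it has finitely many critical points on the nonsingular part of $C\cap\CC^2$, all nondegenerate, and its differential at each singular point does not vanish on the tangent line to any branch. Apply stratified Morse theory \cite[Part II]{GM} to the intersections of $\CC^2\smallsetminus C$ with the growing balls about $x$. At a nonsingular critical point of index $i$, one cell of dimension $i+1$ is attached; for $i=0$, it adds a meridian to the set of generators. At a singular point $P$, the Morse data is the product of the pair $([0,1],\{0,1\})$ and the complex link of the complement, which is a disc with $m_P$ punctures, taken modulo its outer boundary. Hence, only $2$-cells are attached. Thus, $\pi_1(\CC^2\smallsetminus C)$ and its quotient $\Pi$ are generated by $N(x)$ meridians.
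\end{proof}

\subsection{Proof of Theorem~\ref{curvature}}
Choose a local unitary frame $b_0,b_1,b_2$ along the nonsingular part of $C$, so that $b_0$ represents the point and $b_0,b_1$ span the tangent line. At a given point, we can assume that
\[
\dd b_0=b_1\,\dd z,\qquad\dd b_2=-\bar ab_1\,\dd\bar z
\]
and that the curve is parametrized by $p(z)=b_0+zb_1+\frac12az^2b_2+O(z^3)$. Then $k=|a|^2$.

Apart from the points on the line at infinity, which are maxima, $z=0$ is critical for the distance from $x$ if and only if $x=b_0+sb_2$ for some $s\in\CC$. In this case,
\[
\log\bigl(|\<p(z),x>|^2/|p(z)|^2\bigr)=\operatorname{Re}(a\bar sz^2)-|z|^2+O(|z|^3),
\]
so that the distance has a nondegenerate local minimum if and only if $k|s|^2<1$. Since $\dd x=b_1(\dd z-s\bar a\,\dd\bar z)+b_2\,\dd s$, the Fubini--Study volume form of total mass one pulls back to
\[
\frac{2(1-k|s|^2)}{(1+|s|^2)^3}\;\omega\wedge\frac{i}{2\pi}\,\dd s\wedge\dd\bar s .
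\]
By the area formula, the mean value of $N(x)$ equals
\[
\int_C\Bigl(\int_0^{1/k}\frac{2(1-k\tau)}{(1+\tau)^3}\,\dd\tau\Bigr)\,\omega=\int_C\frac{\omega}{1+k}.
\]
The set of points $x$ for which $N(x)$ does not exceed its mean value has positive measure, and Lemma~\ref{Morse} applies to one of them.\qed

\end{document}
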